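\documentclass{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{co}{Corollary}[section]

\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}\,}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{2.1mm}{2.1mm}\medskip}

\begin{document}
\title{{\bf The Levi problem for complete K\"ahler manifolds with Ricci curvature bounded below}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a domain in a Stein manifold that carries a complete K\"ahler-Einstein metric of negative scalar curvature is the complement of an analytic set in its envelope of holomorphy, and that this set can be nonempty in every dimension $n\geq 3$. We also characterize Stein manifolds by the existence of a complete K\"ahler metric whose Ricci curvature and potential are both bounded below.
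\end{abstract}

\section{Introduction}
The subject of this paper is the extent to which a complete K\"ahler metric forces a complex manifold to be Stein. Our aim is to answer this question under a lower bound on the Ricci curvature, and in particular for K\"ahler-Einstein metrics on unbounded domains.

Let $(M,\omega)$ be a connected complete K\"ahler manifold of complex dimension $n$, and let $L$ be a Hermitian holomorphic line bundle on $M$ with curvature form $\Theta$. We call $(M,\omega,L)$ {\bf admissible} if there are constants $K\geq 0$ and $\Lambda\geq 1$ such that
\[
\Ric(\omega)\geq -K\omega,\qquad \omega\leq\Theta\leq\Lambda\omega .
\]
There are two main cases. If $\omega=\ddb U$ has a global potential and Ricci curvature bounded below, we take the trivial bundle with $|1|^2=e^{-U}$. If $-K\omega\leq\Ric(\omega)\leq-\omega$, we take the canonical bundle, for which $\Theta=-\Ric(\omega)$.

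\medskip
\noindent{\bf Remark:} Nothing is assumed about the sectional curvature, the injectivity radius or the volume of unit balls. The manifold may collapse at infinity with unbounded curvature.
\medskip

The question goes back to Grauert \cite{G1}. He showed that the complement of an analytic set in a Stein manifold carries a complete K\"ahler metric, so that completeness alone does not imply pseudoconvexity. He also showed that it does so for domains with real analytic boundary. Ohsawa \cite{O} reduced the regularity to $C^1$, and Diederich and Pflug \cite{DP} only required the domain to be the interior of its closure. Without such a condition the missing set need not be analytic; see Diederich and Forn\ae ss \cite{DF}.

A second line of work puts conditions on the curvature instead of the boundary. Its main result is due to Cheng-Yau \cite{CY2} and Mok-Yau \cite{MY}: a {\em bounded} domain in $\mathbb{C}^n$ carries a complete K\"ahler-Einstein metric if and only if it is pseudoconvex. Boundedness enters the ``only if'' part through the Schwarz lemma, which bounds the volume form from below. In the same spirit, Gao, Yau and Zhou \cite{GYZ} proved that the complement of a subvariety of codimension at least two in a {\em compact} K\"ahler manifold carries no complete K\"ahler-Einstein metric. For coverings of projective manifolds, where the geometry is bounded, Napier \cite{Np} proved holomorphic convexity with respect to high powers of a positive line bundle. To our knowledge, it has not been known what a complete K\"ahler-Einstein metric implies for a general domain in $\mathbb{C}^n$, or for an abstract manifold.

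We first show that the theorem of Mok and Yau does not extend to unbounded domains. {\em For every $n\geq3$ there is a domain in $\mathbb{C}^n$ which is not pseudoconvex and carries a complete K\"ahler metric with $\Ric(\omega)=-\omega$} (theorem \ref{ex}). The domain is obtained by deleting a linear subspace from a pseudoconvex one.

Our main result says that deleting an analytic set is the only way in which pseudoconvexity can fail. {\em If a domain $\Omega$ in a Stein manifold carries a complete K\"ahler metric with $\Ric(\omega)=-\omega$, or a complete K\"ahler metric with a global potential and Ricci curvature bounded below, then $\Omega$ is the complement of an analytic set of codimension at least two in its envelope of holomorphy} (theorem \ref{main}). Thus a lower Ricci bound leaves only domains of the kind found by Grauert. In the K\"ahler-Einstein case the codimensions that occur are exactly $2,\dots,n-1$.

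Behind this is a statement about abstract manifolds, which extends the fact that the complement of an ample divisor is affine. {\em If $(M,\omega,L)$ is admissible, the set where a bounded holomorphic section of $L$ does not vanish is Stein} (theorem \ref{levi}). It follows that every complete K\"ahler-Einstein manifold of negative scalar curvature is covered by Stein complements of pluricanonical divisors. It also gives a differential geometric characterization of Stein manifolds. {\em A connected complex manifold is Stein if and only if it carries a complete K\"ahler metric $\ddb U$ such that $U$ and the Ricci curvature are bounded below} (theorem \ref{char}). The point is that $U$ is not assumed to be proper. Neither lower bound can be dropped.

The usual proofs of holomorphic convexity construct a peak section at each distant point, in a coordinate ball of uniform size. On a collapsing manifold there are no such balls. We use no coordinates at the distant point. We cut off a power of the given section at a scale comparable to the distance, and correct it by solving a $\db$-equation. The correction decays exponentially away from the cutoff region. The passage from integral to pointwise estimates involves only a ratio of volumes, which the Ricci bound controls however thin the manifold is.

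The plan is the following. Section 2 contains the explicit examples. In section 3 we prove the decay estimate for the $\db$-equation, and in section 4 we use it to construct sections. In section 5 we solve the Levi problem for the complement of the zeros of a section. In section 6 we construct the metrics needed for the characterization of Stein manifolds. In section 7 we put the Stein pieces together inside the envelope of holomorphy.

\medskip
\noindent{\bf Remark on conventions:} We write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ and $\Ric(\omega)=-\ddb\log\det(g_{j\bar k})$. For a real function $f$ we have $|\nabla f|^2=2|\db f|^2$ and $\Delta f=2\,{\rm tr}_\omega\ddb f$. For a local holomorphic frame $e$ of $L$ we have $\Theta=-\ddb\log|e|^2$. Geodesic balls are denoted by $B(x,R)$, and $r$ is the distance from a fixed point $p$. Domains are connected, and analytic sets are closed.

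\section{Examples of complete K\"ahler domains}
The examples in this section show that the hypotheses and conclusions of the later theorems cannot be improved in the obvious ways. The first is obtained by applying the ansatz of Calabi \cite{C} twice.

Fix $2\leq l\leq n-1$ and write points of $\mathbb{C}^n$ as $(z,w,w')\in\mathbb{C}^l\times\mathbb{C}\times\mathbb{C}^{n-l-1}$. Let
\[
y=|z|^{2l}|w|^2,\qquad m(y)=\frac{(1+l^2y)^{1/l}-1}{l},\qquad G(y)=\int_0^y\frac{m(t)}{t}\,dt .
\]
Then $G$ is smooth on $[0,\infty)$, and
\begin{equation}\label{ode}
(1+lm)^{l-1}m'=1 .
\end{equation}
Define
\[
\psi=\log|z|^2+G(y)+|w'|^2,\qquad \Omega_l=\{z\neq0,\ \psi<0\}\subset\mathbb{C}^n .
\]
The group $\mathbb{C}^*$ acts freely on $\{z\neq0\}$ by $\lambda\cdot(z,w,w')=(\lambda z,\lambda^{-l}w,w')$, and this action adds $\log|\lambda|^2$ to $\psi$. The quotient is $N=\mathcal{O}_{\mathbb{P}^{l-1}}(-l)\times\mathbb{C}^{n-l-1}$. Let $\pi$ be the quotient map. Then $\ddb\psi=\pi^*\omega_N$ for a smooth form $\omega_N$ on $N$, and $\Omega_l$ is a bundle of punctured discs over $N$. The next lemma identifies $\omega_N$ with the product of Calabi's Ricci-flat metric and a flat metric.

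\begin{lm}\label{calabi}
$\omega_N$ is a complete K\"ahler metric. Its determinant is $1$ in the coordinates $\zeta_j=z_j/z_1$ $(2\leq j\leq l)$, $\xi=z_1^lw$ and $w'$.
\end{lm}
\pf We have $y=(1+|\zeta|^2)^l|\xi|^2$. Put $\omega_{FS}=\ddb\log(1+|\zeta|^2)$. Where $\xi\neq0$,
\[
\omega_N=(1+lm)\,\omega_{FS}+ym'\,i\partial\log y\wedge\db\log y+\ddb|w'|^2 .
\]
This form is nonnegative. By (\ref{ode}) its determinant is
\[
(1+lm)^{l-1}(1+|\zeta|^2)^{-l}\,\frac{ym'}{|\xi|^2}=1 .
\]
By continuity the same holds at $\xi=0$, and by symmetry in the other charts. So $\omega_N$ is positive definite. The function $y$ is proper on $\mathcal{O}_{\mathbb{P}^{l-1}}(-l)$, and $\int^\infty\sqrt{ym'}\,dy/y=\infty$ because $ym'$ grows like $y^{1/l}$. Hence $\omega_N$ is complete.
\eop

\begin{theorem}\label{ex}
Let $U=-(n+1)\log(-\psi)$. Then $\omega=\ddb U$ is a complete K\"ahler metric on $\Omega_l$ with
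\[
\Ric(\omega)=-\omega,\qquad |\nabla U|^2=2(n+1).
\]
The domain $\Omega_l$ is not pseudoconvex. Its envelope of holomorphy is $\Omega_l\cup\{z=0\}$.
\end{theorem}
\pf We have
\begin{equation}\label{ke}
\omega=(n+1)\left(\frac{\pi^*\omega_N}{-\psi}+\frac{i\partial\psi\wedge\db\psi}{\psi^2}\right).
\end{equation}
Since $\partial\psi-dz_1/z_1$ is pulled back from $N$, this form is positive definite. By lemma \ref{calabi}, its determinant in the coordinates $(\log z_1,\zeta,\xi,w')$ is
\[
(n+1)^n(-\psi)^{-(n+1)}=(n+1)^ne^U .
\]
Thus $\Ric(\omega)=-\omega$. Formula (\ref{ke}) also gives $|\partial\psi|^2=\psi^2/(n+1)$, so $|\partial U|^2=n+1$.

Along a curve of finite length, $U$ is therefore bounded. By (\ref{ke}) the projection of the curve to $N$ has finite length, so it stays in a compact set. The map $(\pi,\psi):\Omega_l\to N\times(-\infty,0)$ is a circle bundle, hence proper. So the curve stays in a compact subset of $\Omega_l$, and $\omega$ is complete.

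With the value $-\infty$ on $\{z=0\}$, the function $\psi$ is plurisubharmonic on $\mathbb{C}^n$. Hence $\{\psi<0\}=\Omega_l\cup\{z=0\}$ is pseudoconvex. Since $l\geq2$, every holomorphic function on $\Omega_l$ extends to it.
\eop

The second example is a standard variant of Grauert's construction. It shows what happens without a lower Ricci bound.

\begin{prop}\label{polar}
Let $\psi$ be plurisubharmonic on $\mathbb{C}^n$. Assume that $E=\{\psi=-\infty\}$ is closed and that $\psi$ is smooth outside $E$. Then $\mathbb{C}^n\setminus E$ carries a complete K\"ahler metric with a nonnegative potential.
\end{prop}
\pf Define $\phi$ by
\[
\phi''(t)=\frac{1}{(e+t^2)\log^2(e+t^2)},\qquad \phi'(-\infty)=\phi(-\infty)=0 .
\]
This is possible because $\int_{-\infty}^0|t|\phi''\,dt<\infty$. Let $U=|z|^2+\phi(\psi)\geq0$. Then
\[
\ddb U\geq\ddb|z|^2+\phi''(\psi)\,i\partial\psi\wedge\db\psi .
\]
By upper semicontinuity $\psi\to-\infty$ at every point of $E$. Since $\int_{-\infty}^0\sqrt{\phi''}\,dt=\infty$, the metric is complete.
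\eop

\noindent{\bf Remark:} For instance, take $a_0=0$ and $a_j=(1/j,0)$ in $\mathbb{C}^2$, and let $\psi=\sum_{j\geq 0}2^{-j}\log|z-a_j|^2$. The set $E=\{a_j\}$ is not analytic, and $\mathbb{C}^2\setminus E$ is not Stein.

\section{Estimate for the $\db$-equation}
Throughout sections 3 and 4, $(M,\omega,L)$ is admissible and $k$ is a positive integer with
\begin{equation}\label{k}
k\geq1200\,nK .
\end{equation}
When $L$ is trivial with $|1|^2=e^{-U}$, we also allow $k$ to be any positive real number satisfying (\ref{k}). Then $L^k$ means the trivial bundle with $|1|^2=e^{-kU}$. We put $\rho=k^{-1/2}$. The constants $C_1,C_2,C_3$ depend only on $n$ and $\Lambda$.

The Bishop-Gromov theorem and the inequality $\sqrt{2nK}\leq\sqrt k/24$ give
\begin{equation}\label{bg}
\frac{\Vol B(y,R)}{\Vol B(y,\rho)}\leq(\sqrt kR)^{2n}e^{\sqrt kR/24}\qquad{\rm for}\ y\in M,\ R\geq\rho .
\end{equation}

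\begin{lm}\label{mean}
If $v$ is a holomorphic section of $L^k$ on $B(y,\rho)$, then
\[
|v(y)|^2\leq\frac{C_1}{\Vol B(y,\rho)}\int_{B(y,\rho)}|v|^2 .
\]
\end{lm}
\pf We use the mean value inequality of Li and Schoen \cite{LS}. On a complete Riemannian manifold with Ricci curvature at least $-K$, the value of a nonnegative subharmonic function at the centre of a ball of radius $\rho$ is at most a constant times its average over the ball. The constant depends only on the dimension and on an upper bound for $K\rho^2$.

Since $v$ is holomorphic,
\[
\Delta|v|^2\geq-2k({\rm tr}_\omega\Theta)|v|^2\geq-2n\Lambda k|v|^2 .
\]
So $|v|^2\cosh(\sqrt{2n\Lambda k}\,t)$ is subharmonic on the ball of radius $\rho$ about $(y,0)$ in $M\times\mathbb{R}$. On this ball the second factor lies between $1$ and $\cosh\sqrt{2n\Lambda}$. The ball is contained in $B(y,\rho)\times(-\rho,\rho)$ and contains $B(y,\rho/2)\times(-\rho/2,\rho/2)$. Since $K\rho^2\leq1$, the lemma follows from the mean value inequality and volume doubling.
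\eop

The next lemma is an estimate of Agmon type \cite{A}. For similar estimates in $\mathbb{C}^n$ see Delin \cite{Dl}. We give the proof because it is essential here that no second derivatives of the weight appear.

\begin{lm}\label{agmon}
Let $\eta\neq0$ be a smooth, compactly supported, $\db$-closed $(0,1)$-form with values in $L^k$, and let $\delta$ be the distance from its support. There is a smooth section $v$ of $L^k$ such that $\db v=\eta$ and
\[
\int_M|v|^2e^{\sqrt k\,\delta}\leq\frac8k\int_M|\eta|^2 .
\]
\end{lm}
\pf Let $D=\db+\db^*$. Regard $L^k$-valued $(0,1)$-forms as $(n,1)$-forms with values in $L^k\otimes K_M^{-1}$. This bundle has curvature $k\Theta+\Ric(\omega)\geq\frac k2\omega$. The Bochner-Kodaira inequality gives
\begin{equation}\label{bk}
\|DW\|^2=\|\db W\|^2+\|\db^*W\|^2\geq\frac k2\|W\|^2 .
\end{equation}
Since $\omega$ is complete, this holds for every $(0,1)$-form $W$ with $W,DW\in L^2$ \cite[Chapter VIII]{D}. Hence the equation $(\db\db^*+\db^*\db)w=\eta$ has a solution $w$ in the domain of the Laplacian, and $w$ is smooth by elliptic regularity. The form $\db^*\db w=\eta-\db\db^*w$ is $\db$-closed and orthogonal to $\ker\db$, so it vanishes. Thus $v=\db^*w$ satisfies $\db v=\eta$.

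For $T>0$ let $\varphi=\frac12\sqrt k\min(\delta,T)$ and $W=e^\varphi w$. The function $\varphi$ is bounded and Lipschitz. The commutator $c=[D,\varphi]$ is an operator of order zero, and
\[
|cW|^2=|\db\varphi|^2|W|^2\leq\frac k8|W|^2 .
\]
By (\ref{bk}), $\|cW\|\leq\frac12\|DW\|$. We have
\[
Dw=e^{-\varphi}(DW-cW),\qquad D(e^{2\varphi}w)=e^{\varphi}(DW+cW).
\]
Since $\varphi=0$ on the support of $\eta$, it follows that
\[
\frac34\|DW\|^2\leq\|DW\|^2-\|cW\|^2={\rm Re}\,(Dw,D(e^{2\varphi}w))={\rm Re}\,(\eta,W)\leq\sqrt{\frac2k}\,\|\eta\|\,\|DW\| .
\]
Therefore
\[
\|e^\varphi v\|\leq\|e^\varphi Dw\|\leq\frac32\|DW\|\leq2\sqrt{\frac2k}\,\|\eta\| .
\]
Now let $T\to\infty$.
\eop

\begin{prop}\label{point}
The section $v$ of lemma \ref{agmon} satisfies
\[
|v(y)|^2\leq\frac{C_2\,e^{-\sqrt k\,\delta(y)}}{k\,\Vol B(y,\rho)}\int_M|\eta|^2\qquad\mbox{whenever }\delta(y)\geq\rho .
\]
\end{prop}
\pf On $B(y,\rho)$ the section $v$ is holomorphic and $\sqrt k\,\delta\geq\sqrt k\,\delta(y)-1$. Apply lemmas \ref{mean} and \ref{agmon}.
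\eop

\section{Basic estimate}
We apply proposition \ref{point} twice. The first application separates a distant point from a large ball about $p$. In the case of a real $k$, it is to be read with $s=1$ and $s^k=1$.

\begin{prop}\label{basic}
Let $s$ be a holomorphic section of $L$. Let $x\in M$ and $d=r(x)$, and assume that $\sqrt k\,d\geq4$. There is a holomorphic section $\sigma$ of $L^k$ on $M$ such that
\[
\max\left(|\sigma(x)-s^k(x)|^2,\ \sup_{B(p,d/12)}|\sigma|^2\right)\leq C_3\,e^{-\sqrt k\,d/16}\sup_{B(p,2d)}|s|^{2k}.
\]
\end{prop}
\pf Let $A$ be the supremum on the right. Choose a smooth function $\chi$ with compact support in $B(x,2d/3)$, equal to $1$ on $B(x,d/3)$, with $|\nabla\chi|\leq6/d$. Let $\eta=s^k\db\chi$. Since $B(x,d)\subset B(p,2d)$,
\[
\frac1k\int_M|\eta|^2\leq\frac{18A}{kd^2}\Vol B(x,d)\leq2A\,\Vol B(x,d).
\]
Take $v$ from lemma \ref{agmon} (or $v=0$ if $\eta=0$), and put $\sigma=\chi s^k-v$. This section is holomorphic. It equals $s^k-v$ at $x$ and $-v$ on $B(p,d/12)$.

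Let $y=x$ or $y\in B(p,d/12)$. In both cases $\delta(y)\geq d/4\geq\rho$ and $B(x,d)\subset B(y,3d)$. Proposition \ref{point} and (\ref{bg}) give
\[
|v(y)|^2\leq2C_2A\,e^{-\sqrt k\,d/4}\,\frac{\Vol B(y,3d)}{\Vol B(y,\rho)}\leq2C_2A\,(3\sqrt k\,d)^{2n}e^{-\sqrt k\,d/8}.
\]
Since $t^{2n}e^{-t/16}$ is bounded for $t\geq0$, the estimate follows.
\eop

The second application provides bounded sections. The power $k$ is allowed to depend on the point, so local coordinates can be used.

\begin{prop}\label{free}
For every $p\in M$ there are an integer $k\geq1$ and a bounded holomorphic section $s$ of $L^k$ with $s(p)\neq0$.
\end{prop}
\pf Since $\Theta>0$, there is a holomorphic frame $e$ of $L$ on a small neighbourhood $V\subset B(p,1)$ of $p$ with $|e(p)|=1$ and $|e|<1$ on $V\setminus\{p\}$. Let $\chi\in C^\infty_c(V)$ be equal to $1$ near $p$, and let $\eta=e^k\db\chi$. There are $c,C>0$ independent of $k$ such that
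\[
\int_M|\eta|^2\leq C\exp(-ck),\qquad \Vol B(p,\rho)\geq ck^{-n}.
\]
Take $v$ from lemma \ref{agmon} and put $s=\chi e^k-v$. By proposition \ref{point}, $|v(p)|\to0$ as $k\to\infty$. Fix $k$ satisfying (\ref{k}) with $|v(p)|<1$. Then $s(p)\neq0$.

Let $R=r(y)\geq2$. Then $\delta(y)\geq R-1\geq\rho$ and $B(p,1)\subset B(y,R+1)$. Proposition \ref{point} and (\ref{bg}) give
\[
|s(y)|^2=|v(y)|^2\leq C'(R+1)^{2n}\exp\left(-\sqrt k(R-1)+\frac{\sqrt k(R+1)}{24}\right),
\]
with $C'$ independent of $y$. Hence $s$ is bounded.
\eop

\section{Stein open subsets}
We use the solution of the Levi problem by Grauert \cite{G2} in the form given by Narasimhan \cite{Nr}: a complex manifold with a continuous strictly plurisubharmonic exhaustion function is Stein. For a compact subset $E$ of a complex manifold $Y$, let
\[
\hat E=\{x\in Y:\ \varphi(x)\leq\max_E\varphi\ \mbox{ for all continuous plurisubharmonic }\varphi\mbox{ on }Y\}.
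\]
The following consequence is standard.

\begin{lm}\label{hull}
Suppose that $Y$ has a smooth strictly plurisubharmonic function $U$, and that $\hat E$ is compact for every compact $E\subset Y$. Then $Y$ is Stein.
\end{lm}
\pf Exhaust $Y$ by compact sets $E_j=\hat E_j$ with $E_j\subset{\rm int}\,E_{j+1}$. For each point of the compact set $E_{j+2}\setminus{\rm int}\,E_{j+1}$ there is a continuous plurisubharmonic function which is negative on $E_j$ and greater than $j$ near that point. Take the maximum of $0$ and finitely many of them. This gives a continuous plurisubharmonic $\varphi_j\geq0$ which vanishes on $E_j$ and exceeds $j$ on $E_{j+2}\setminus{\rm int}\,E_{j+1}$. The locally finite sum $e^U+\sum_j\varphi_j$ is a continuous strictly plurisubharmonic exhaustion function.
\eop

Let $k_0$ be the least positive integer satisfying (\ref{k}).

\begin{theorem}\label{levi}
Let $(M,\omega,L)$ be admissible, and let $s\not\equiv0$ be a holomorphic section of $L$. Assume that $s$ is bounded, or more generally that
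\[
\log|s|^2\leq\epsilon r+C_0
\]
for some constants $C_0$ and $0\leq\epsilon<1/(32\sqrt{k_0})$. Then $M_s=\{s\neq0\}$ is Stein.
\end{theorem}
\pf The function $U=-\log|s|^2$ is strictly plurisubharmonic on $M_s$. Let $E\subset M_s$ be compact, let $\hat E$ be its hull in $M_s$, and put $b=\min_E|s|>0$. Testing with $U$ shows that $|s|\geq b$ on $\hat E$. So $\hat E$ is closed in $M$. By completeness and lemma \ref{hull}, it suffices to show that $\hat E$ is bounded.

Let $x\in\hat E$, with $d=r(x)$ so large that $d\geq4$ and $E\subset B(p,d/12)$. Take $\sigma$ from proposition \ref{basic} with $k=k_0$. The function $f=\sigma/s^k$ is holomorphic on $M_s$. Since $|s|\geq b$ at $x$ and on $E$,
\begin{equation}\label{sep}
\max\left(|f(x)-1|^2,\ \max_E|f|^2\right)\leq C_3\,b^{-2k}e^{-\sqrt k\,d/16}\sup_{B(p,2d)}|s|^{2k}.
\end{equation}
The supremum is at most $e^{k(2\epsilon d+C_0)}$, and $2\epsilon k<\sqrt k/16$. So the right side is less than $1/4$ once $d$ exceeds a bound independent of $x$. In that case $|f(x)|>\frac12>\max_E|f|$, which contradicts $x\in\hat E$.
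\eop

\noindent{\bf Remark:} The constant $1/(32\sqrt{k_0})$ is not optimal, but linear growth is the correct threshold. In theorem \ref{ex} the section $s=1$ satisfies $\log|s|^2=-U\leq\sqrt{2n+2}\;r+C_0$, and $\Omega_l$ is not Stein.
\medskip

For nonnegative Ricci curvature we can let $k$ tend to zero, and a quadratic bound is enough.

\begin{theorem}\label{nonneg}
There is $\epsilon_n>0$, depending only on $n$, with the following property. If $\omega=\ddb U$ is a complete K\"ahler metric on a connected manifold $M$, $\Ric(\omega)\geq0$, and $U\geq-\epsilon_nr^2-C_0$ for some $C_0$, then $M$ is Stein.
\end{theorem}
\pf Here $K=0$, $\Lambda=1$, $L$ is trivial and $s=1$. Choose $T\geq4$ with $C_3e^{1-T/16}\leq1/8$, and put $\epsilon_n=1/(4T^2)$. Repeat the proof of theorem \ref{levi} with the real number $k=T^2/d^2$. The right side of (\ref{sep}) is at most
\[
C_3\,b^{-2k}e^{-T/16}e^{4\epsilon_nT^2+kC_0}\leq\frac18\,b^{-2k}e^{kC_0}.
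\]
As $d\to\infty$ we have $k\to0$, so this is less than $1/4$ for large $d$.
\eop

In particular, a complete Calabi-Yau manifold with a K\"ahler potential bounded below is Stein, whatever its volume growth.

\begin{theorem}\label{cover}
Let $(M,\omega,L)$ be admissible. Every point of $M$ lies in a Stein open set $\{s\neq0\}$, where $s$ is a bounded holomorphic section of a positive power of $L$. In particular, a complete K\"ahler manifold with $-K\omega\leq\Ric(\omega)\leq-\omega$ is covered by Stein complements of pluricanonical divisors.
\end{theorem}
\pf Take $k$ and $s$ from proposition \ref{free}. The triple $(M,\omega,L^k)$ is admissible with $k\Lambda$ in place of $\Lambda$, so theorem \ref{levi} applies.
\eop

\section{The converse}
In this section we construct the required metric on an arbitrary Stein manifold. We follow the exhaustion method of \cite{CY2,MY}, with a twisting term that makes the limit complete.

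We need the following case of the theorem of Cheng and Yau \cite[section 4]{CY2}. Let $D=\{\varrho<0\}$ be a relatively compact open set in a complex manifold, where $\varrho$ is smooth and strictly plurisubharmonic near $\bar D$ and $d\varrho\neq0$ on $\partial D$. Let $\mu$ be a smooth positive volume form near $\bar D$. Then there is a smooth strictly plurisubharmonic function $U$ on $D$ with $(\ddb U)^n=e^U\mu$, such that $U+(n+1)\log(-\varrho)$ is bounded and $\ddb U$ is uniformly equivalent to $-\ddb\log(-\varrho)$.

\begin{prop}\label{conv}
Every connected Stein manifold $Y$ carries a complete K\"ahler metric $\omega=\ddb U$ with $U\geq0$ and $\Ric(\omega)\geq-\omega$.
\end{prop}
\pf Let $F:Y\to\mathbb{C}^N$ be a proper holomorphic embedding. Put $\varphi=|F|^2$ and $\omega_0=\ddb\varphi$. The metric $\omega_0$ is complete. Since $\varphi$ is proper, there is a smooth convex increasing function $\chi$ with $\chi(t)\geq t$ and
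\[
\ddb\chi(\varphi)+\Ric(\omega_0)\geq\omega_0 .
\]
Let $c_j\uparrow\infty$ be regular values of $\varphi$, and let $Y_j=\{\varphi<c_j\}$. The theorem of Cheng and Yau gives functions $U_j$ on $Y_j$, tending to $+\infty$ at $\partial Y_j$, such that $\omega_j=\ddb U_j$ satisfies
\begin{equation}\label{ma}
\omega_j^n=e^{U_j-\chi(\varphi)}\omega_0^n,\qquad\mbox{and hence}\qquad\Ric(\omega_j)\geq-\omega_j+\omega_0 .
\end{equation}

At a minimum point of $U_j-\varphi$ we have $\omega_j\geq\omega_0$, so $U_j\geq\chi(\varphi)\geq\varphi$ there. At a minimum point of $U_j-U_{j+1}$ on $Y_j$ we have $\omega_j\geq\omega_{j+1}$, so $U_j\geq U_{j+1}$ there. Therefore
\begin{equation}\label{c0}
\varphi\leq U_{j+1}\leq U_j\qquad{\rm on}\ Y_j .
\end{equation}

Let $\tau={\rm tr}_{\omega_j}\omega_0=\sum_a|\partial F_a|^2_{\omega_j}$. The Bochner formula and (\ref{ma}) give
\[
\frac12\Delta_{\omega_j}\tau\geq\langle\Ric(\omega_j),\omega_0\rangle_{\omega_j}\geq-\tau+|\omega_0|^2_{\omega_j}\geq-\tau+\frac{\tau^2}{n}.
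\]
Since $\omega_j$ dominates a positive multiple of $\omega_0/(c_j-\varphi)$, the function $\tau$ tends to $0$ at $\partial Y_j$. So it has an interior maximum, where $\tau\leq n$. Thus $\omega_j\geq\omega_0/n$ on $Y_j$.

By (\ref{ma}) and (\ref{c0}), $\omega_j^n$ is locally uniformly bounded. Hence the metrics $\omega_j$ are uniformly equivalent to $\omega_0$ on each compact set. By the interior Evans-Krylov and Schauder estimates, $U_j$ converges smoothly on compact sets to a function $U\geq\varphi\geq0$. The limit $\omega=\ddb U$ satisfies $\omega\geq\omega_0/n$, so it is complete. It also satisfies $\Ric(\omega)\geq-\omega$.
\eop

\begin{theorem}\label{char}
A connected complex manifold is Stein if and only if it carries a complete K\"ahler metric $\omega=\ddb U$ such that $U$ and $\Ric(\omega)$ are bounded below.
\end{theorem}
\pf The condition is necessary by proposition \ref{conv}. It is sufficient by theorem \ref{levi}, applied to the trivial bundle with $|1|^2=e^{-U}$ and to $s=1$.
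\eop

\noindent{\bf Remark:} By theorem \ref{ex} the bound on $U$ cannot be dropped, even for K\"ahler-Einstein metrics. By proposition \ref{polar} the bound on the Ricci curvature cannot be dropped.

\section{The envelope of holomorphy}
Let $\Omega$ be a domain in a Stein manifold $X$. By Rossi \cite{R}, it has an envelope of holomorphy $\hat\Omega$. This is a connected Stein manifold that contains $\Omega$ as an open subset, has a local biholomorphism to $X$ extending the inclusion, and to which every holomorphic function on $\Omega$ extends. A holomorphic line bundle on $X$ is a direct summand of a trivial bundle. So its holomorphic sections over $\Omega$ extend to sections of its pullback to $\hat\Omega$.

We use two more classical results. The first is the theorem of Docquier and Grauert \cite{DG}: a locally pseudoconvex open subset of a Stein manifold is Stein. The second is a case of the division theorem of Skoda \cite{Sk}. Let $G\subset\mathbb{C}^n$ be a pseudoconvex open set, let $q\notin G$, and let $\varphi$ be plurisubharmonic on $G$ with $\int_G|z-q|^{-2n-2}e^{-\varphi}<\infty$. Then there are holomorphic functions $f_1,\dots,f_n$ on $G$ with
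\begin{equation}\label{skoda}
\sum_j(z_j-q_j)f_j=1,\qquad\int_G|f_j|^2|z-q|^{-2n}e^{-\varphi}<\infty .
\end{equation}

The following lemma is a case of a theorem of Grauert and Remmert \cite{GR}. We include a short proof.

\begin{lm}\label{fill}
Let $B\subset\mathbb{C}^n$ be a ball, let $s\not\equiv0$ be holomorphic on $B$, and let $A=\{s=0\}$. If $G\subset B\setminus A$ is a pseudoconvex open set, then the interior $G^*$ of $G\cup A$ is pseudoconvex.
\end{lm}
\pf We may assume that $G$ is nonempty. Let $\delta_G$ be the Euclidean distance to $\partial G$, so that $\varphi=-(2n+2)\log\delta_G$ is plurisubharmonic on $G$. Let $q\in B\setminus(G\cup A)$. Since $|z-q|\geq\delta_G(z)$ on $G$, we obtain $f_j$ as in (\ref{skoda}). As $G$ is bounded, $\delta_G^{n+1}f_j\in L^2(G)$.

Near a point of $G^*\cap A$, the function $\delta_G$ is the distance to $A$, so $|s|\leq C\delta_G$ there. Hence $F_j=s^{n+1}f_j$ is locally square integrable on $G^*$, and it extends holomorphically across $A$. Thus for each $q\in B\setminus(G\cup A)$ there are $F_j\in\mathcal{O}(G^*)$ with
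\begin{equation}\label{bez}
\sum_j(z_j-q_j)F_j=s^{n+1}.
\end{equation}

Suppose that $G^*$ is not an open set of holomorphy. Then there are a connected open set $W\not\subset G^*$ and a nonempty open set $V\subset W\cap G^*$ such that every holomorphic function on $G^*$ agrees on $V$ with a holomorphic function on $W$. Applying this to $1/\ell$, for affine functions $\ell$ without zeros in $B$, shows that $W\subset B$. Since $W$ is open and not contained in $G^*$, it contains a point $q\notin G\cup A$. The identity (\ref{bez}) for this $q$ extends from $V$ to $W$. At $z=q$ it gives $s(q)=0$, a contradiction.
\eop

\begin{theorem}\label{main}
Let $\Omega$ be a domain in a Stein manifold $X$. Suppose that $(\Omega,\omega,L)$ is admissible, where the holomorphic line bundle $L$ is the restriction of one on $X$. This holds in particular if $\Omega$ carries a complete K\"ahler metric $\omega$ such that either
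\begin{itemize}
\item[{\rm (a)}] $-K\omega\leq\Ric(\omega)\leq-\omega$, or
\item[{\rm (b)}] $\Ric(\omega)\geq-K\omega$ and $\omega=\ddb U$ for some smooth function $U$ on $\Omega$.
\end{itemize}
Then $Z=\hat\Omega\setminus\Omega$ is an analytic subset of $\hat\Omega$, possibly empty, of codimension at least two.
\end{theorem}
\pf Let $s\not\equiv0$ be a bounded holomorphic section of a positive power of $L$ over $\Omega$. Let $A_s\subset\hat\Omega$ be the zero set of its extension. By theorem \ref{levi}, $\Omega\setminus A_s$ is Stein, so its intersection with any coordinate ball of $\hat\Omega$ is pseudoconvex. By lemma \ref{fill}, the interior $\Omega^*$ of $\Omega\cup A_s$ is locally pseudoconvex in $\hat\Omega$. Hence $\Omega^*$ is Stein.

We claim that a Stein open set $\Omega'\subset\hat\Omega$ that contains $\Omega$ as a dense subset is all of $\hat\Omega$. Otherwise $\Omega'$ has a boundary point, and some holomorphic function on $\Omega'$ is unbounded along a sequence converging to it. The restriction of this function to $\Omega$ extends to $\hat\Omega$. By density the extension agrees with the original function on $\Omega'$, which is a contradiction.

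Since $A_s$ is nowhere dense, the claim applies to $\Omega^*$. So $\Omega\cup A_s=\hat\Omega$, that is, $Z\subset A_s$. This holds for every $s$. By proposition \ref{free}, no point of $\Omega$ lies in all the sets $A_s$. Therefore
\[
Z=\bigcap_sA_s ,
\]
and $Z$ is a proper analytic subset. If $Z$ had an irreducible component $H$ of codimension one, then $\hat\Omega\setminus H$ would be a Stein open set containing $\Omega$ as a dense subset. This contradicts the claim.
\eop

When the complement of the domain is known to be small, no hypothesis on the K\"ahler class is needed.

\begin{co}
Let $D\subset\mathbb{C}^n$, $n\geq2$, be a convex domain, and let $E\subset D$ be a closed subset of zero $(2n-3)$-dimensional Hausdorff measure. If $D\setminus E$ carries a complete K\"ahler metric with Ricci curvature bounded below, then $E$ is complex analytic.
\end{co}
\pf Holomorphic functions extend across closed sets of this size (Shiffman \cite{Sh}), so $D$ is the envelope of holomorphy of $D\setminus E$. Closed positive $(1,1)$-currents also extend across them as closed positive currents (Harvey \cite{H}). Since $D$ is convex, the extension of the K\"ahler form is $\ddb U$ for a plurisubharmonic function $U$, which is smooth outside $E$. Now apply case (b) of theorem \ref{main}.
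\eop

It remains to see which codimensions occur for K\"ahler-Einstein metrics. Isolated points are excluded by a maximum principle argument of the kind used in \cite{MY,GYZ}.

\begin{theorem}
Let $\Omega$ be a domain in a Stein manifold of dimension $n$ that carries a complete K\"ahler metric with $\Ric(\omega)=-\omega$. Then $\hat\Omega\setminus\Omega$ is an analytic set, and each of its irreducible components has codimension between $2$ and $n-1$. Each of these codimensions occurs for a domain in $\mathbb{C}^n$.
\end{theorem}
\pf By theorems \ref{main} and \ref{ex}, we only have to show that $Z=\hat\Omega\setminus\Omega$ has no isolated point when $n\geq2$. Suppose that $q$ is one. Let $B$ be a small coordinate ball centred at $q$ with $\bar B\cap Z=\{q\}$, and put $u=\log\det(g_{j\bar k})$. Then $\ddb u=\omega$ on $\bar B\setminus\{q\}$. Since $n\geq2$, the maximum principle on complex lines missing $q$ shows that $u$ is bounded above.

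By completeness, for every $R$ the geodesic ball $B(x,R)$ lies in $B\setminus\{q\}$ when $x$ is close enough to $q$. The coordinates $z_j$ are bounded harmonic functions on $B(x,1)$. The gradient estimate of Cheng and Yau \cite{CY1} therefore bounds $|dz_j|_\omega$ near $q$. Hence $u$ is also bounded below.

By the Laplacian comparison theorem, $h=\sqrt{1+{\rm dist}(x,\cdot)^2}$ satisfies $\Delta h\leq C$ in the weak sense, with $C>0$ independent of $x$. Since $\Delta u=2n$, the function $u-2nh/C$ is subharmonic on $B(x,R)$. The maximum principle gives
\[
\inf u-\frac{2n}{C}\leq\sup u-\frac{2nR}{C}.
\]
This is impossible for large $R$.
\eop

\noindent{\bf Remark:} We do not know whether the conclusion of theorem \ref{main} holds for every complete K\"ahler metric with Ricci curvature bounded below, with no condition on its class. We also have not determined which pairs $(\hat\Omega,Z)$ arise from complete K\"ahler-Einstein metrics.

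\begin{thebibliography}{99}
\bibitem{A} S. Agmon, {\em Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem{C} E. Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{CY1} S.-Y. Cheng and S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, Comm. Pure Appl. Math. 28 (1975).
\bibitem{CY2} S.-Y. Cheng and S.-T. Yau, On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{Dl} H. Delin, Pointwise estimates for the weighted Bergman projection kernel in $\mathbb{C}^n$, using a weighted $L^2$ estimate for the $\db$ equation, Ann. Inst. Fourier 48 (1998).
\bibitem{D} J.-P. Demailly, {\em Complex analytic and differential geometry}, Institut Fourier, Grenoble.
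\bibitem{DF} K. Diederich and J. E. Forn\ae ss, Thin complements of complete K\"ahler domains, Math. Ann. 259 (1982).
\bibitem{DP} K. Diederich and P. Pflug, \"Uber Gebiete mit vollst\"andiger K\"ahlermetrik, Math. Ann. 257 (1981).
\bibitem{DG} F. Docquier and H. Grauert, Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten, Math. Ann. 140 (1960).
\bibitem{GYZ} P. Gao, S.-T. Yau and W. Zhou, Nonexistence for complete K\"ahler-Einstein metrics on some noncompact manifolds, Math. Ann. 369 (2017).
\bibitem{G1} H. Grauert, Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik, Math. Ann. 131 (1956).
\bibitem{G2} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, Ann. of Math. 68 (1958).
\bibitem{GR} H. Grauert and R. Remmert, Konvexit\"at in der komplexen Analysis, Comment. Math. Helv. 31 (1956).
\bibitem{H} R. Harvey, Removable singularities for positive currents, Amer. J. Math. 96 (1974).
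\bibitem{LS} P. Li and R. Schoen, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds, Acta Math. 153 (1984).
\bibitem{MY} N. Mok and S.-T. Yau, Completeness of the K\"ahler-Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions, Proc. Sympos. Pure Math. 39, Part 1, Amer. Math. Soc., 1983.
\bibitem{Np} T. Napier, Convexity properties of coverings of smooth projective varieties, Math. Ann. 286 (1990).
\bibitem{Nr} R. Narasimhan, The Levi problem for complex spaces II, Math. Ann. 146 (1962).
\bibitem{O} T. Ohsawa, On complete K\"ahler domains with $C^1$-boundary, Publ. Res. Inst. Math. Sci. 16 (1980).
\bibitem{R} H. Rossi, On envelopes of holomorphy, Comm. Pure Appl. Math. 16 (1963).
\bibitem{Sh} B. Shiffman, On the removal of singularities of analytic sets, Michigan Math. J. 15 (1968).
\bibitem{Sk} H. Skoda, Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).
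\end{thebibliography}

\end{document}
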